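\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\DeclareMathOperator{\cl}{cl}
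\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GM}{GM}
\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\CSP}{CSP}

\title{Efficient Algorithms and Optimal Bounds for\\ Code and CSP Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sparsifier of a linear code is a reweighted set of coordinates that preserves the weight of every codeword to within a factor $1\pm\eps$. Khanna, Putterman and Sudan (STOC 2025) gave a polynomial-time algorithm that finds a sparsifier of size $\widetilde O(n/\eps^2)$ for a code of dimension $n$, and used it to sparsify many constraint satisfaction problems (CSPs). Basu, Kothari, Meka and Tudose (2026) removed the logarithmic factors for binary codes, with an algorithm that takes exponential time.

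In this work (1) we give a randomized \emph{polynomial-time} algorithm that finds sparsifiers of the \emph{optimal} size $O(n/\eps^2)$ over \emph{every} field, and more generally for the quotients of every matroid of rank $n$; (2) we show that every weighted set system of chain length $n$ has a sparsifier of size $O(n/\eps^2)$.

Item (1) yields efficient linear-size sparsifiers for affine CSPs over Abelian groups, for cuts in hypergraphs and hedge-graphs, and for Cayley graphs over $\F_2^n$. Item (2) is existential. For each fixed $\eps$, it shows that the weighted sparsifiability of every CSP equals its chain length up to a constant factor. Our main tool is a decomposition of an arbitrary codeword into clusters that can be guessed by a random exploration which does not know the codeword.
\end{abstract}

\newpage
{\small\tableofcontents}
\newpage

\section{Introduction}

We determine, up to a constant factor, how far a linear code can be sparsified in polynomial time, and we derive the consequences for CSPs, hypergraphs and Cayley graphs. We first recall the problem and what is known about it, and then state the results.

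\subsection{Code and CSP sparsification}

All the problems we consider are special cases of one definition. We write $w(A)=\sum_{e\in A}w_e$.

\begin{definition}
Let $\calF$ be a family of subsets of a finite set $E$, and let $w\in\R_{\ge0}^E$. A \emph{$(1\pm\eps)$-sparsifier} of $(\calF,w)$ is a vector $w'\in\R_{\ge0}^E$ with $\supp w'\subseteq\supp w$ and
\[
(1-\eps)\,w(A)\le w'(A)\le(1+\eps)\,w(A)\qquad\text{for all }A\in\calF .
\]
Its \emph{size} is $|\supp w'|$.
\end{definition}

For a code $\calC\subseteq\F^m$, we take $E=[m]$ and let $\calF$ consist of the supports of the codewords \cite{KPS24}. An instance of $\CSP(P)$, for a predicate $P:\Sigma^r\to\{0,1\}$, is a weighted set $E$ of constraints, each of which applies $P$ to an $r$-tuple of the $n$ variables. Here $\calF$ contains, for each assignment, the set of constraints it satisfies \cite{KK15}.

\subsection{Motivation}

The model for these questions is cut sparsification of graphs. Bencz\'ur and Karger \cite{BK96} achieved $O(n\log n/\eps^2)$ edges. Batson, Spielman and Srivastava \cite{BSS12} achieved $O(n/\eps^2)$ edges in polynomial time, and this is optimal for $\eps>1/\sqrt n$ \cite{ACK16}.

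Beyond graphs, one has had to give up either the optimal size or the polynomial running time. Khanna, Putterman and Sudan proved that codes of dimension $n$ have near-linear size sparsifiers \cite{KPS24}. They then made the construction efficient and extended it to Abelian groups \cite{KPS25}. Quanrud \cite{Qua24} gave an efficient construction of size $O(n\log m/\eps^2)$ for the quotients of a matroid of rank $n$ on $m$ elements, which also covers codes. Recently, Basu, Kothari, Meka and Tudose \cite{BKMT26}, building on the $\ell_1$ sparsifiers of Reis and Rothvoss \cite{RR26}, sparsified Cayley graphs over an Abelian group $\Gamma$ to $O(\log|\Gamma|/\eps^2)$ generators in time polynomial in $|\Gamma|$. For binary codes this gives size $O(n/\eps^2)$ in time $2^{O(n)}$.

For general CSPs, Brakensiek and Guruswami \cite{BG25} showed that weighted sparsifiability is governed, up to polylogarithmic factors, by a parameter called the chain length $\CL$. The best bound we know of is $O(\CL\cdot\mathrm{polylog}(\CL/\eps)/\eps^2)$, due to Brakensiek, Guruswami and Putterman \cite{BGP26}. (Unweighted instances are governed by a smaller parameter, the non-redundancy \cite{BG25,LMW26}. Those bounds are incomparable with ours.)

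This leaves two questions. Does the linear bound hold beyond binary codes, with no dependence on the alphabet? And can it be reached in polynomial time?

\subsection{Our Results}

Throughout, $\eps\in(0,1)$ and $n\ge1$. Input weights are rational, and ``with high probability'' means with probability at least $1-1/(10n)$.

\paragraph{Optimal Code Sparsification}
Our main result answers both questions.

\begin{theorem}\label{thm:code}
There is a randomized algorithm that, given a generating matrix of a code $\calC\subseteq\F^m$ of dimension $n$ over any field $\F$, nonnegative weights, and $\eps$, outputs with high probability a $(1\pm\eps)$-sparsifier of $\calC$ of size $O(n/\eps^2)$. It uses polynomially many bit operations and field operations. The implied constant is absolute.
\end{theorem}

The size is optimal over every field for $\eps>1/\sqrt n$. Indeed, every cut of a graph is the support of a word in the code $\{(x_u-x_v)_{uv}:x\in\F^n\}$, so the lower bound of \cite{ACK16} applies. The same algorithm gives the following.

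\begin{corollary}\label{cor:apps}
In randomized polynomial time one can compute, with high probability:
\begin{enumerate}
\item for any weighted hypergraph or hedge-graph on $n$ vertices, a $(1\pm\eps)$ cut sparsifier with $O(n/\eps^2)$ hyperedges or hedges;
\item for any weighted Cayley graph over $\F_2^n$, given by its generators, a $(1\pm\eps)$ spectral Cayley sparsifier with $O(n/\eps^2)$ generators.
\end{enumerate}
\end{corollary}

To our knowledge, even the existence of the sparsifiers in the first item is new. The previous bound for hypergraphs was $O(n\log n/\eps^2)$ \cite{CKN20}.

\paragraph{CSP Sparsification}
Following \cite{KPS25}, a predicate $P:\{0,1\}^r\to\{0,1\}$ has \emph{degree $\ell$} over an Abelian group $\Gamma$ if some polynomial of degree at most $\ell$ with coefficients in $\Gamma$ is nonzero exactly on $P^{-1}(1)$. It is \emph{affine} if $\ell=1$. For affine predicates, \cite{KPS25} obtain size $\widetilde O(n\min(r^4,\log^2|\Gamma|)/\eps^2)$.

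\begin{theorem}\label{thm:csp}
For a fixed predicate $P:\{0,1\}^r\to\{0,1\}$ with $r\ge2$, instances of $\CSP(P)$ can be $(1\pm\eps)$-sparsified in randomized polynomial time to the following sizes:
\begin{enumerate}
\item $O(n\min(r\log r,\log|\Gamma|)/\eps^2)$ if $P$ is affine over an Abelian group $\Gamma$;
\item $O_r(n^\ell/\eps^2)$ if $P$ has degree $\ell\ge1$ over an Abelian group;
\item $O_r(n^{r-1}/\eps^2)$ if $|P^{-1}(1)|\ne1$.
\end{enumerate}
\end{theorem}

In particular, the periodic symmetric predicates of \cite{KPS25}, which are affine, have efficient sparsifiers of linear size.

\subsection{Technical Theorems}

A \emph{quotient} of a matroid is the complement of a flat \cite{Qua24}. The results above follow from the next theorem.

\begin{theorem}\label{thm:matroid}
There is a randomized polynomial-time algorithm that, given a rank oracle for a matroid of rank at most $n$, nonnegative weights, and $\eps$, outputs with high probability a $(1\pm\eps)$-sparsifier of size $O(n/\eps^2)$ for the family of all quotients.
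\end{theorem}

If we ask only for existence, no structure is needed. The \emph{chain length} $\CL(\calF)$ is the largest $k$ for which there are $e_1,\dots,e_k\in E$ and $A_1,\dots,A_k\in\calF$ with $e_i\in A_i$ for all $i$, and $e_j\notin A_i$ for all $j<i$.

\begin{theorem}\label{thm:chain}
Every weighted set system $(\calF,w)$ has a $(1\pm\eps)$-sparsifier of size $O(\CL(\calF)/\eps^2)$.
\end{theorem}

As observed in \cite{BG25}, rapidly decreasing weights on $e_1,\dots,e_k$ force a sparsifier to keep all $k$ elements. So for every predicate over every alphabet, and every fixed $\eps$, the worst-case sparsifier size of weighted $n$-variable instances equals their maximum chain length up to a constant factor.

\subsection{Conclusions}

The bound $O(n/\eps^2)$ known for graph cuts thus holds for all set systems, and it is attained efficiently for all matroids. Three limitations remain. Our algorithm is randomized, its running time is a large polynomial, and we have no efficient version of Theorem~\ref{thm:chain} for general CSPs.

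\paragraph{Organization:}
Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:decomp} proves the decomposition theorem, from which Section~\ref{sec:sparsify} derives Theorems~\ref{thm:matroid} and~\ref{thm:code}. Section~\ref{sec:abelian} proves Theorem~\ref{thm:csp}, Section~\ref{sec:chain} proves Theorem~\ref{thm:chain}, and Section~\ref{sec:apps} proves Corollary~\ref{cor:apps}.

\section{An Overview of Techniques}\label{sec:overview}

\subsection{Previous work of \cite{KPS25} and \cite{BKMT26}}

The algorithms of \cite{KPS25,Qua24} sample coordinates independently. This costs a factor $\log n$ already for the complete graph. The alternative, used in \cite{RR20,RR26,BKMT26} and here, is to find a \emph{partial coloring}. This is a vector $x\in[-1,1]^m$ with $\Omega(m)$ entries equal to $-1$, such that
\[
\Big|\sum_{e\in A}w_ex_e\Big|\le O\big(\sqrt{n/m}\big)\,w(A)\qquad\text{for all }A\in\calF .
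\]
One replaces $w_e$ by $w_e(1+x_e)$ and repeats.

\paragraph{Algorithmic challenge:} In \cite{BKMT26}, $x$ is found using a separation oracle for these inequalities. Such an oracle has to optimize a linear function over all codewords, which is NP-hard in general. We therefore need to satisfy the inequalities without checking them.

\paragraph{Large alphabets:} The volume estimate of \cite{BKMT26} uses a symmetry among the characters of the group, and it pays the logarithm of their number. A general matroid has no such symmetry.

\subsection{Towards an efficient algorithm}

Take unit weights, and let $R$ be a random set of density $p=\Theta(n/m)$. A typical element lies in the span of $R$. If we delete from $R$ the elements of a quotient $A$, then all of $A$ leaves the span, and on average only $O(|A|)$ elements leave in total. We split the part that leaves into clusters. For a cut in a graph, one may think of a cluster as a union of components of $R\setminus A$.

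The key point is that each cluster is still visible when all the other clusters are put back into $R$. Hence a cluster that involves $h$ sampled elements can be guessed with probability $\exp(-O(h))$, by drawing a fresh random set and exploring it from one element. There is no factor $\log n$ in the exponent, and the exploration does not know $A$.

The clusters overlap, and they include elements outside $A$. We repair this in rounds with geometrically shrinking corrections, in the manner of Dudley's chaining. The result is an exact decomposition. It reduces the exponentially many inequalities to $m$ convex conditions, one for each starting element.

To satisfy these conditions we run a random walk in the style of Lovett and Meka \cite{LM15}, with multiplicative potentials as in \cite{LRR17}. Clusters that are guessed with inverse-polynomial probability are sampled and controlled explicitly. The others need no attention, because the walk is subgaussian.

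\subsection{Sparsifying arbitrary set systems}

Theorem~\ref{thm:chain} follows the volume strategy of \cite{RR26,BKMT26}, with a different volume estimate. As in \cite{BG25}, we use the VC dimension of a union-closed family. The map $u\mapsto1-\ee^{-u}$ sends the weighted cone generated by $\calF$ into the convex hull of such a family, whose VC dimension is at most $\CL(\calF)$. By duality, a random coloring has small error after a mild increase of the weights. The Brunn--Minkowski inequality then removes the increase.

\section{Preliminaries}\label{sec:prelim}

The letters $C,C_1,C_2$ denote absolute constants, and $t_+=\max(t,0)$. The ground set $E$ has a fixed linear order, which we use for all scans unless stated otherwise. We write $K-g$ and $K+g$ for deleting and adding an element.

We refer to \cite{Oxl11} for matroids, and write $\rk$ for rank and $\cl$ for closure. An element $g\in K$ is a \emph{coloop of $K$} if $g\notin\cl(K-g)$. A set $B$ is \emph{independent over} $Q$ if $\rk(Q\cup B)=\rk(Q)+|B|$.

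\begin{definition}
For $K\subseteq E$ and $f\in E$, the set of elements of $K$ that are \emph{needed} to span $f$ is
\[
N_K(f)=\{g\in K:\ f\in\cl(K)\setminus\cl(K-g)\}.
\]
All its members are coloops of $K$.
\end{definition}

The first fact is the uniqueness of fundamental circuits in the contraction by $Q$.

\begin{fact}\label{fact:support}
Let $B$ be independent over $Q$, let $f\in\cl(Q\cup B)$, and let $J\subseteq B$. Then $f\in\cl(Q\cup J)$ if and only if $N_{Q\cup B}(f)\cap B\subseteq J$.
\end{fact}

\begin{fact}[Margulis--Russo formula]\label{fact:russo}
If $R$ contains each element of $G\subseteq E$ independently with probability $\sigma\in(0,1)$, then
\[
\frac{d}{d\sigma}\E\rk(R)=\sum_{e\in G}\Pr[e\notin\cl(R-e)]=\frac{\E|G\setminus\cl(R)|}{1-\sigma}=\frac{\E[\text{number of coloops of }R]}{\sigma}.
\]
\end{fact}

The next identity underlies the sampling lemma of Karger, Klein and Tarjan \cite{KKT95}. It follows by conditioning on the past.

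\begin{fact}\label{fact:scan}
Suppose that elements are scanned in order and $f$ is picked with probability $q_f$, where $q_f$ and a number $c_f\ge0$ are determined by the past. Then $\E\sum_f q_fc_f=\E\sum_{f\text{ picked}}c_f$.
\end{fact}

Finally, we record the standard iteration of partial colorings \cite{RR20}.

\begin{claim}\label{clm:iterate}
Suppose that for every $w\ge0$ with support size $m\ge C_1n$ we can find $x\in[-1,1]^{\supp w}$ with at least $m/8$ entries equal to $-1$, such that $|\sum_{e\in A}w_ex_e|\le C_1\sqrt{n/m}\;w(A)$ for all $A\in\calF$. Then repeatedly replacing $w_e$ by $w_e(1+x_e)$ yields a $(1\pm\eps)$-sparsifier of size at most $C_2n/\eps^2$, for any sufficiently large constant $C_2$.
\end{claim}

\begin{proof}
Stop as soon as the support has size at most $C_2n/\eps^2$. The support sizes $m_t$ before this point shrink by a factor of at least $8/7$ in each step. So the relative errors sum to at most $16C_1\eps/\sqrt{C_2}\le\eps/2$. The total distortion lies in $[1-\eps/2,\ee^{\eps/2}]\subseteq[1-\eps,1+\eps]$.
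\end{proof}

\section{A Decomposition Theorem for Matroids}\label{sec:decomp}

In this section we fix a matroid on $E$ and a rational $p\in(0,1/2]$. There are no weights yet.

\begin{definition}\label{def:stable}
Let $\mu$ be the law of the following random set $R$: choose $\sigma$ uniformly in $[0,p]$, and include each element independently with probability $\sigma$. The set of \emph{stable} elements of $R$ is
\[
Y(R)=\{f\in\cl(R):N_R(f)=\emptyset\}.
\]
We put $\pi_e=\Pr_{R\sim\mu}[e\in Y(R)]$.
\end{definition}

Since $\sigma/(1-\sigma)\le2p$, we have
\begin{equation}\label{eq:ratio}
\mu(R)\le(2p)^{|R\setminus R'|}\,\mu(R')\qquad\text{whenever }R'\subseteq R.
\end{equation}

\begin{definition}
A \emph{test} is a pair $(u,\kappa)$ with $u\in\R^E$, $\|u\|_2\le1$ and $\kappa\ge1$. For a distribution $\calD$ on tests and $x\in\R^E$, let
\[
H(\calD,x)=\E_{(u,\kappa)\sim\calD}\Big[\ee^{\kappa}\big(|\langle u,x\rangle|-66\sqrt\kappa\big)_+\Big].
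\]
\end{definition}

\begin{theorem}\label{thm:decomp}
There are distributions $\calD_a$ on tests, one for each $a\in E$, which can be sampled in expected polynomial time, such that for every quotient $A$ and every $x\in\R^E$,
\[
\Big|\sum_{e\in A}\pi_ex_e\Big|\le C\sqrt p\,\sum_{a\in A}\big(1+H(\calD_a,x)\big).
\]
\end{theorem}

Sections~\ref{ssec:clusters} and~\ref{ssec:local} decompose a given quotient, and are used only in the analysis. Section~\ref{ssec:guess} defines the distributions $\calD_a$.

\subsection{Splitting a Quotient into Clusters}\label{ssec:clusters}

Fix a quotient $A$, and let $F=E\setminus A$ be the complementary flat. Draw $R\sim\mu$ and put
\[
Y=Y(R),\qquad Q=R\cap F,\qquad U=\cl(R)\setminus\cl(Q).
\]
Since $\cl(Q)\subseteq F$, we have $A\cap\cl(R)\subseteq U$ and $U\cap R=A\cap R$. Let $B$ be the lexicographically first maximal subset of $R\cap A$ that is independent over $Q$. Put $K_0=Q\cup B$, so that $\cl(K_0)=\cl(R)$.

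For $f\in U$ and $J\subseteq B$, define
\[
S(f)=N_{K_0}(f)\cap B,\qquad \deg f=|N_R(f)\cap Q|,\qquad U_J=\{f\in U:S(f)\cap J\ne\emptyset\}.
\]
By Fact~\ref{fact:support}, $S(f)$ is nonempty and $U_J=\cl(R)\setminus\cl(K_0\setminus J)$. Finally, let $Z$ be the set of coloops of $Q$ that are not coloops of $R$.

\begin{claim}\label{clm:moments}
We have $\E|B|\le\E|R\cap A|\le p|A|$, $\ \E|U|\le2|A|$, and $\E|Z|\le p|A|$.
\end{claim}

\begin{proof}
The first statement is clear. Write $\E_\sigma$ for expectation given $\sigma$, and let $\phi(\sigma)=\E_\sigma[\rk(R)-\rk(Q)]$. Then $\phi(0)=0$ and $\phi(p)\ge0$, so $\int_0^p\phi'\ge0$. Apply Fact~\ref{fact:russo} to $G=E$ and $G=F$, and subtract. This gives
\[
(1-\sigma)\phi'(\sigma)=|A|-\E_\sigma|U|,\qquad \sigma\phi'(\sigma)\le\E_\sigma|R\cap A|-\E_\sigma|Z|=\sigma|A|-\E_\sigma|Z|.
\]
For the second relation we used that a coloop of $R$ lying in $F$ is also a coloop of $Q$. Integrating,
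\[
\int_0^p\frac{\E_\sigma|U|}{1-\sigma}\,d\sigma\le\int_0^p\frac{|A|}{1-\sigma}\,d\sigma\le2p|A|,\qquad \int_0^p\frac{\E_\sigma|Z|}{\sigma}\,d\sigma\le p|A|.
\]
The left sides are at least $p\,\E|U|$ and $\E|Z|$, respectively.
\end{proof}

We now grow a set $T\subseteq U\setminus B$ of \emph{marked} elements. At any moment:
\begin{itemize}
\item the \emph{clusters} are the connected components of the hypergraph with vertex set $B$ and edges $S(f)$, $f\in T$;
\item the \emph{multiplicity} of $f\in U$ is the number of clusters that meet $S(f)$;
\item an element $f\in U$ is \emph{settled} if it has multiplicity $1$ and lies in $A\cup\cl(Q\cup(T\cap F))$.
\end{itemize}
Multiplicities never increase, and a settled element stays settled. All marked elements and all elements of $B$ are settled. Let $\ell=\lceil\log_2(1/p)\rceil$.

\begin{algorithm}[H]
\caption{Mark$(A,R)$}\label{alg:mark}
Round $-1$: mark all of $(R\cap A)\setminus B$.\\
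Round $0$: scan $U\setminus R$, and mark $f$ with probability $p\,2^{-\deg f}$.\\
Round $i$, for $i=1,\dots,\ell$: scan $U\cap Y$. If $f$ is currently unsettled and has multiplicity $d$, mark it with probability $\min(1,2^ipd)$.
\end{algorithm}

Let $T_i$, $\calJ_i$ and $d_i(f)$ denote the marked set, the set of clusters and the multiplicity of $f$ after round $i$. Note that if $J\in\calJ_i$ and $f\in T_i\cap U_J$, then $S(f)\subseteq J$. After round $\ell$, every element of $U\cap Y$ is settled. If $f$ is marked in a positive round, its \emph{charge} is its multiplicity just before it is marked.

\begin{claim}\label{clm:charge}
Let $1\le i\le\ell$. For each $J\in\calJ_i$, the elements of $U_J$ marked in rounds $1,\dots,i$ have total charge at most $3|J|$. Moreover,
\[
\E\sum_{\substack{f\in U\cap Y\\ \text{unsettled after round }i}}d_i(f)^2\le3\cdot2^{-i}|A|.
\]
\end{claim}

\begin{proof}
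A mark of charge $d\ge2$ lowers the number of clusters inside $J$ by $d-1\ge d/2$. So these marks have total charge at most $2|J|$. A mark of charge $1$ is placed on an element of $F\setminus\cl(Q\cup(T\cap F))$. It therefore raises the rank of $Q\cup(T\cap F\cap U_J)$, which is a subset of $\cl(Q\cup J)$. This happens at most $|J|$ times.

Suppose that $f\in U\cap Y$ is unsettled after round $i$. Then it was unsettled at its turn in that round, with a multiplicity $d\ge d_i(f)$, and it was not marked. Hence its marking probability was $q_f=2^ipd<1$, and $2^ip\,d_i(f)^2\le q_fd$. By Fact~\ref{fact:scan}, the expected sum of $q_fd$ over the round is the expected total charge of the round. This is at most $3\,\E|B|\le3p|A|$.
\end{proof}

For $1\le i\le\ell$ and $J\in\calJ_i$, define the \emph{piece}
\begin{equation}\label{eq:piece}
I_{i,J}=Y\setminus\cl\big((K_0\setminus J)\cup(T_i\cap F\cap U_J)\big)\ \subseteq\ Y\cap U_J,
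\end{equation}
and the vectors
\begin{equation}\label{eq:v}
v_{1,J}=\one_{I_{1,J}},\qquad v_{i,J}=\one_{I_{i,J}}-\sum_{J'\in\calJ_{i-1},\,J'\subseteq J}\one_{I_{i-1,J'}}\quad(i\ge2).
\end{equation}

\begin{lemma}\label{lem:telescope}
We have $\sum_{i=1}^\ell\sum_{J\in\calJ_i}v_{i,J}=\one_{A\cap Y}$, and $\E\sum_{J\in\calJ_i}\|v_{i,J}\|_2^2\le8\cdot2^{-i}|A|$ for each $i$.
\end{lemma}

\begin{proof}
All the vectors involved vanish outside $U\cap Y$. Let $f\in U\cap Y$ be settled after round $i$, and let $J\in\calJ_i$ be the cluster containing $S(f)$. Then $f$ lies in no piece of that round except possibly $I_{i,J}$. We show that $f\in I_{i,J}$ if and only if $f\in A$. Put $T'=T_i\cap F\cap U_J$.

If $f\in F$, then $f\in\cl(Q\cup(T_i\cap F))$. Marked elements outside $U_J$ lie in $\cl(K_0\setminus J)$, so $f\notin I_{i,J}$.

If $f\in A$, then $f\notin\cl(Q\cup T')$, since that flat is contained in $F$. Both $Q\cup T'$ and $(Q\cup T')+f$ lie in $\cl(Q\cup J)$, so $B\setminus J$ is independent over each of them. Adding $B\setminus J$ raises both ranks by the same amount. Hence $f\notin\cl(Q\cup T'\cup(B\setminus J))$, that is, $f\in I_{i,J}$.

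The double sum telescopes to $\sum_{J\in\calJ_\ell}\one_{I_{\ell,J}}$. By what we just proved, this is $\one_{A\cap Y}$.

Now let $i\ge2$. If $f$ is settled after round $i-1$, then $v_{i,J}(f)=0$ for all $J$. Otherwise, $|v_{i,J}(f)|$ is at most the number of clusters of $\calJ_{i-1}$ inside $J$ that meet $S(f)$, and so $\sum_Jv_{i,J}(f)^2\le d_{i-1}(f)^2$. Claim~\ref{clm:charge} gives the bound $6\cdot2^{-i}|A|$. For $i=1$, the expectation is at most $\E\sum_{f\in U\cap Y}d_1(f)\le\E|U|+\frac32|A|\le4|A|$.
\end{proof}

\subsection{Clusters Are Local}\label{ssec:local}

Let $1\le i\le\ell$ and $J\in\calJ_i$. We delete from $R$ only the marked elements that belong to $J$, and set
\[
K_J=R\setminus(T_{-1}\cap U_J).
\]
Thus $K_0\subseteq K_J\subseteq R$. Let $Z_J$ be the set of coloops of $K_J$ that are neither in $J$ nor coloops of $R$.

\begin{claim}\label{clm:local}
The following hold.
\begin{enumerate}
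\item For every $J'\subseteq J$ we have $\cl(K_J\setminus J')=\cl(K_0\setminus J')$. In particular, $N_{K_J}(f)\cap J$ equals $S(f)\cap J$ for $f\in U$, and is empty for $f\notin U$.
\item $\sum_{J\in\calJ_i}|Z_J|\le|B|+|Z|$.
\item For $f\in U_J$ we have $|N_{K_J}(f)\setminus(J\cup Z_J)|\ge\deg f$, with equality if $S(f)\subseteq J$.
\end{enumerate}
\end{claim}

\begin{proof}
The first item holds because $K_J\setminus K_0=T_{-1}\setminus U_J\subseteq\cl(K_0\setminus J)$.

For the other two, suppose that $K_0\subseteq K\subseteq R$ and that $g$ is a coloop of $K$. Then $\rk(K-g)=\rk(K_0)-1$, which forces
\begin{equation}\label{eq:coloop}
g\text{ is a coloop of }K_0\qquad\text{and}\qquad\cl(K-g)=\cl(K_0-g).
\end{equation}

By \eqref{eq:coloop}, each $g\in Z_J$ lies in $B$ or is a coloop of $Q$. So $Z_J\subseteq B\cup Z$. Suppose that $g\in Z_J\cap Z_{J'}$ for distinct $J,J'\in\calJ_i$. No marked element lies in both $U_J$ and $U_{J'}$, so $R=K_J\cup K_{J'}$. By \eqref{eq:coloop}, $R-g\subseteq\cl(K_0-g)$. Then $g$ is a coloop of $R$, a contradiction. The sets $Z_J$ are therefore disjoint, which proves the second item.

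If $g$ is a coloop of $R$, then \eqref{eq:coloop} shows that $g$ belongs to all or to none of $N_R(f)$, $N_{K_J}(f)$ and $N_{K_0}(f)$. Hence
\[
N_{K_J}(f)\setminus(J\cup Z_J)=N_R(f)\setminus J .
\]
This set consists of $N_R(f)\cap Q$ and a subset of $S(f)\setminus J$, which proves the third item.
\end{proof}

We measure the cost of guessing a cluster $J\in\calJ_i$ by its \emph{size}
\[
h_{i,J}=|J|+|Z_J|+\sum_{f\in T_i\cap U_J}(1+\deg f)+\Big\lceil p\sum_{f\in U_J}2^{-\deg f}\Big\rceil .
\]
Stable elements have degree $0$, so $|Y\cap U_J|\le h_{i,J}/p$. The entries of $v_{i,J}$ are at most $|J|$ in absolute value. Therefore
\begin{equation}\label{eq:norm}
\|v_{i,J}\|_2\le h_{i,J}^{3/2}/\sqrt p\le\ee^{h_{i,J}}/\sqrt p .
\end{equation}

\begin{lemma}\label{lem:size}
For $1\le i\le\ell$ we have $\E\sum_{J\in\calJ_i}h_{i,J}\le13\,p|A|$.
\end{lemma}

\begin{proof}
We use Claim~\ref{clm:moments} throughout. The first two terms of $h_{i,J}$ sum to at most $2|B|+|Z|$, which has expectation at most $3p|A|$.

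Consider the third term. Elements marked in round $-1$ lie in $R$ and are not coloops of $R$, so they have degree $0$. They contribute at most $|R\cap A|$. Given $R$, round $0$ contributes at most $p\sum_{f\in U}(1+\deg f)2^{-\deg f}\le p|U|$ in expectation. The later rounds mark at most $3|B|$ elements, all of degree $0$. The total expectation is at most $6p|A|$.

The fourth term sums to at most
\[
|B|+p\sum_{f\in U}2^{-\deg f}d_i(f)\le|B|+p|U|+\sum_{f\in U\setminus R}p\,2^{-\deg f}\,(d_0(f)-1),
\]
since elements of $U\cap R$ have multiplicity $1$. In round $0$, marking an element of current multiplicity $d\ge d_0(f)$ lowers the number of clusters by $d-1$. By Fact~\ref{fact:scan}, the last sum has expectation at most $\E|B|$. So the fourth term contributes at most $4p|A|$.
\end{proof}

\subsection{An Efficient Algorithm for Guessing a Cluster}\label{ssec:guess}

A \emph{description} is a tuple $\omega=(i,h,K,J,T,\lambda)$, where $i,h\ge1$, $\ \emptyset\ne J\subseteq K\subseteq E$, $\ T\subseteq E\setminus K$, and $\lambda:T\to\{-1,0,\dots,i\}\times\{0,1\}$. The description of a cluster $J\in\calJ_i$ is
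\[
(i,\ h_{i,J},\ K_J,\ J,\ T_i\cap U_J,\ \lambda),
\]
where $\lambda(f)$ records the round in which $f$ was marked and whether $f\in F$. We say that this description \emph{occurs} in the run of Algorithm~\ref{alg:mark}.

The vector $v_{i,J}$ can be computed from the description in polynomial time, \emph{without knowing $A$}. Indeed, $R$ is the union of $K$ and the elements of $T$ with round $-1$, and $R$ determines $Y$. By Claim~\ref{clm:local}(1), $S(f)=N_K(f)\cap J$ for $f\in T$. These sets and the labels determine the clusters of $\calJ_{i-1}$ inside $J$. By the same claim, $K_0$ may be replaced by $K$ in \eqref{eq:piece}, both for $J$ and for these smaller clusters. For an arbitrary description $\omega$, let $v(\omega)$ be the result of this computation. The \emph{test of $\omega$} is
\[
(u_\omega,\kappa_\omega)=\big(v(\omega)/\|v(\omega)\|_2,\ 13\,ih\big),
\]
with $u_\omega=0$ if $v(\omega)=0$. We define $\calD_a$ to be the law of the test of the description returned by Algorithm~\ref{alg:guess}.

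\begin{algorithm}[H]
\caption{Guess$(a)$}\label{alg:guess}
Draw integers $i,h\ge1$ independently, with probabilities $2^{-i}$ and $2^{-h}$.\\
Draw $K'\sim\mu$. Set $K=K'+a$, $\hat J=\{a\}$ and $\hat Z=\hat T=\emptyset$.\\
\While{some unexamined $f\notin K$ has $N_K(f)\cap\hat J\ne\emptyset$}{
Examine the first such $f$, and let $L_f=N_K(f)\setminus(\hat J\cup\hat Z)$.\\
Select $f$ with probability $p\,2^{-|L_f|}$.\\
\If{$f$ is selected}{
Add $f$ to $\hat T$, and choose $\lambda(f)\in\{-1,\dots,i\}\times\{0,1\}$ uniformly.\\
Independently put each element of $L_f$ into $\hat J$, into $\hat Z$, or into neither, each with probability $1/3$.}
}
\Return{$(i,h,K,\hat J,\hat T,\lambda)$}
\end{algorithm}

\begin{lemma}\label{lem:guess}
For every description $\omega=(i,h,K,J,T,\lambda)$ and every $a\in J$,
\[
\Pr[\omega\text{ occurs}]\le p\,\ee^{12ih}\,\Pr[\mathrm{Guess}(a)=\omega],
\]
where the left side is over $R\sim\mu$ and the coins of Algorithm~\ref{alg:mark}.
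\end{lemma}

\begin{proof}
We may assume that $\omega$ occurs with positive probability. It determines $R$. As $A$ is fixed, it also determines $B$, $U_J$, $Z_J$, the sets $S(f)$ and the degrees. Let $t=|T|$, and let $t'$ be the number of elements of $T$ with round $-1$. Then $t'+1\le t+1\le h$.

\emph{The left side.} By \eqref{eq:ratio}, $\mu(R)\le(2p)^{t'+1}\mu(K-a)$. Given $R$, implement Algorithm~\ref{alg:mark} with one independent uniform variable in $[0,1]$ for each pair of a round and an element. If $\omega$ occurs, then up to round $i$ the clusters inside $J$ are merged only by elements of $T$. So $\omega$ determines the charge $c_f$ of each $f\in T$ that has a positive round.

The occurrence of $\omega$ thus forces $t-t'$ specified uniform variables to fall below specified thresholds. These thresholds are at most $p$ in round $0$, and at most $2^ipc_f$ in the later rounds. By Claim~\ref{clm:charge}, $\sum c_f\le3h$, so $\prod(2^ic_f)\le2^{3ih+3h}$. Hence
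\[
\Pr[\omega\text{ occurs}]\le\mu(K-a)\,p^{t+1}\,2^{h+3ih+3h}\le\mu(K-a)\,p^{t+1}\,\ee^{5ih}.
\]

\emph{The right side.} Consider the following run of Guess$(a)$. It draws $i$, $h$ and $K'=K-a$. It selects an examined element exactly when that element lies in $T$, and labels it correctly. It puts elements of $J$ into $\hat J$, elements of $Z_J$ into $\hat Z$, and all other elements into neither.

By Claim~\ref{clm:local}(1), this run examines only elements of $U_J$. Since $J$ is connected by the sets $S(f)$ with $f\in T$, the run ends with $\hat J=J$ and $\hat T=T$. So it returns $\omega$.

By Claim~\ref{clm:local}(3), every examined $f$ has $|L_f|\ge\deg f$. Since $1-y\ge\ee^{-2y}$ on $[0,1/2]$, the decisions not to select have total probability at least
\[
\exp\Big(-2p\sum_{f\in U_J}2^{-\deg f}\Big)\ge\ee^{-2h}.
\]
Each $f\in T$ contributes the factor $p\,6^{-|L_f|}/(2i+4)$. An element of $J\cup Z_J$ lies in $L_f$ for at most one $f\in T$. By Claim~\ref{clm:local}(3), $L_f$ has exactly $\deg f$ other elements when $f\in T$. So $\sum_{f\in T}|L_f|\le h$, and
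\[
\Pr[\mathrm{Guess}(a)=\omega]\ge2^{-i-h}\,\mu(K-a)\,\ee^{-2h}\,p^t\,6^{-h}(2i+4)^{-h}\ge\mu(K-a)\,p^t\,\ee^{-7ih}.
\]
Here we used $2i+4\le6^i$ and $144\,\ee^2\le\ee^7$. Comparing the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Algorithm~\ref{alg:guess} does not depend on $A$, and it runs in expected polynomial time. We have $\sum_{e\in A}\pi_ex_e=\E\langle\one_{A\cap Y},x\rangle$. By Lemma~\ref{lem:telescope},
\[
\Big|\sum_{e\in A}\pi_ex_e\Big|\le66\,\E\sum_{\omega\text{ occurs}}\|v(\omega)\|_2\sqrt{\kappa_\omega}\;+\;\E\sum_{\omega\text{ occurs}}\|v(\omega)\|_2\big(|\langle u_\omega,x\rangle|-66\sqrt{\kappa_\omega}\big)_+ .
\]
Apply the Cauchy--Schwarz inequality to each round separately. By Lemmas~\ref{lem:telescope} and~\ref{lem:size}, the first expectation is at most
\[
\sum_{i\ge1}\sqrt{8\cdot2^{-i}|A|}\cdot\sqrt{13i\cdot13\,p|A|}=O(\sqrt p\,|A|).
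\]
In the second expectation, group the descriptions by the first element $a$ of $J$, which lies in $A$. By \eqref{eq:norm} and Lemma~\ref{lem:guess},
\[
\Pr[\omega\text{ occurs}]\cdot\|v(\omega)\|_2\le\sqrt p\;\ee^{\kappa_\omega}\Pr[\mathrm{Guess}(a)=\omega].
\]
So the second expectation is at most $\sqrt p\sum_{a\in A}H(\calD_a,x)$.
\end{proof}

\section{Sparsifying Matroids and Codes}\label{sec:sparsify}

We first add weights to Theorem~\ref{thm:decomp} and remove the factors $\pi_e$. We then find a partial coloring that passes the tests. In the two lemmas below, $m=|E|$ exceeds a large absolute constant.

\subsection{Dealing with Weights}

\begin{lemma}\label{lem:weights}
Given a matroid of rank at most $n$ on $m\ge2048\,n$ elements and positive weights $w$, a randomized polynomial-time algorithm outputs a set $X\subseteq E$ and expected polynomial-time samplers for distributions $\calD_a$ $(a\in E)$ on tests. With probability at least $1-1/m$ we have $|X|\ge m/2$, and
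\[
\Big|\sum_{e\in A}w_ex_e\Big|\le O\big(\sqrt{n/m}\big)\sum_{a\in A}w_a\big(1+H(\calD_a,x)\big)
\]
for every quotient $A$ and every $x\in[-1,1]^E$ supported on $X$.
\end{lemma}

\begin{proof}
Let $p=1024\,n/m$, $\ j(e)=\lceil\log_2w_e\rceil$ and $E_j=\{e:j(e)\ge j\}$. In this proof, $\pi_e$ is the probability from Definition~\ref{def:stable} for the matroid restricted to $E_{j(e)}$.

We first show that most $\pi_e$ are large. Draw $R\sim\mu$ on $E$, condition on $\sigma$, and split $R$ at random into two disjoint sets $R_1,R_2$. Each of them is an independent-coin sample of rate $\sigma/2$. If both $R_1\cap E_{j(e)}$ and $R_2\cap E_{j(e)}$ span $e$, then $e$ is stable for $R\cap E_{j(e)}$.

Scan $E$ by decreasing weight. At most $n$ elements of $R_1$ lie outside the span of the earlier elements of $R_1$. By Fact~\ref{fact:scan}, the expected number of elements of $E$ that lie outside the span of the earlier elements of $R_1$ is at most $2n/\sigma$. The same holds for $R_2$. Treating the case $\sigma<p/16$ trivially, we get
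\[
\sum_e(1-\pi_e)\le\frac m{16}+\frac{64n}{p}=\frac m8 .
\]
So at least $m/2$ elements have $\pi_e\ge3/4$. By sampling, compute estimates $\hat\pi_e$ that are all within $1/m$ of $\pi_e$, with probability at least $1-1/m$. Let $X=\{e:\hat\pi_e\ge1/2\}$.

Let $D_j$ be the diagonal matrix whose entry at $e$ is $w_e/(2^{j+1}\hat\pi_e)$ if $e\in X$ and $j(e)=j$, and $0$ otherwise. Its entries lie in $[0,1]$. Let $\calD_{a,j}$, for $a\in E_j$, be the distributions that Theorem~\ref{thm:decomp} gives for the restriction to $E_j$. To sample from $\calD_a$, choose an integer $j\le j(a)$ with probability $2^{j-j(a)-1}$, draw $(u,\kappa)\sim\calD_{a,j}$, and output $(D_ju,\kappa)$.

The set $A\cap E_j$ is a quotient of the restriction to $E_j$. Applying Theorem~\ref{thm:decomp} to the vectors $D_jx$ gives
\begin{align*}
\Big|\sum_{e\in A\cap X}\frac{\pi_e}{\hat\pi_e}w_ex_e\Big|
&\le C\sqrt p\sum_{j\in\Z}2^{j+1}\sum_{a\in A\cap E_j}\big(1+H(\calD_{a,j},D_jx)\big)\\
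&=C\sqrt p\sum_{a\in A}2^{j(a)+2}\big(1+H(\calD_a,x)\big).
\end{align*}
Here $2^{j(a)+2}\le8w_a$. Dropping the factors $\pi_e/\hat\pi_e$ changes the left side by at most $2w(A)/m$.
\end{proof}

\subsection{A Partial Coloring That Passes the Tests}

\begin{lemma}\label{lem:walk}
Given $X\subseteq E$ with $|X|\ge m/2$ and samplers for distributions $\calD_a$ $(a\in E)$ on tests, a randomized polynomial-time algorithm finds, with probability $1-O(1/m)$, a vector $x\in[-1,1]^E$ supported on $X$ such that
\begin{enumerate}
\item at least $m/4$ coordinates satisfy $|x_e|\ge1-1/m$, and
\item $H(\calD_a,x)\le200$ for all $a\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a test \emph{small} if $\kappa\le\ln m$, and \emph{large} otherwise. Split $H(\calD_a,x)=H^{\rm s}_a(x)+H^{\rm l}_a(x)$ accordingly. Since $t_+\le\ee^{t\sqrt\kappa}$, every test satisfies
\begin{equation}\label{eq:exp}
\ee^\kappa\big(|\langle u,x\rangle|-66\sqrt\kappa\big)_+\le\ee^{-65\kappa}\big(\ee^{\sqrt\kappa\langle u,x\rangle}+\ee^{-\sqrt\kappa\langle u,x\rangle}\big).
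\end{equation}

\emph{Sampling the small tests.} Draw $N=m^5$ tests from each $\calD_a$. Let $\hat H_a(x)$ be the resulting empirical estimate of $H^{\rm s}_a(x)$, in which large tests count as $0$. On $[-1,1]^E$, the contribution of a small test lies in $[0,m^{3/2}]$ and is $m$-Lipschitz. The cube has a Euclidean $(1/m)$-net of size $m^{O(m)}$. By Hoeffding's inequality, the estimate at a net point is too small by $1$ with probability at most $\exp(-2m^2)$. So with probability at least $1-1/m$,
\begin{equation}\label{eq:uniform}
H^{\rm s}_a(x)\le\hat H_a(x)+3\qquad\text{for all }a\in E\text{ and }x\in[-1,1]^E .
\end{equation}
Let $\mathcal L_a$ be the list of the vectors $y=\pm\sqrt\kappa\,u$, over the small tests drawn from $\calD_a$.

\emph{The walk.} Let $\gamma=m^{-2}$. We start at $x=0$ and add $64/\gamma^2$ steps $\delta_1,\delta_2,\dots$. After $t$ steps, put
\[
\Theta_y=\prod_{s\le t}\big(1+\langle y,\delta_s\rangle\big),\qquad\Phi_a=\frac1{2N}\sum_{y\in\mathcal L_a}\Theta_y .
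\]
A coordinate $e$ is \emph{frozen} once $|x_e|\ge1-1/m$. An index $a$ is \emph{blocked} from the first time that $\Phi_a\ge64$. Let $V$ be the space of vectors that are supported on the unfrozen coordinates of $X$ and are orthogonal to $\sum_{y\in\mathcal L_a}\Theta_y\,y$ for every blocked $a$. The next step is $\gamma$ times the orthogonal projection onto $V$ of a fresh uniform vector in $\{\pm1\}^E$.

Each step has norm at most $m^{-3/2}$. So $x$ stays in the cube, and $|\langle y,\delta_s\rangle|\le1/2$ for all listed $y$. Each $\Phi_a$ is a nonnegative martingale that starts at a value at most $1$. It is constant once $a$ is blocked, so $\Phi_a\le96$ at all times.

\emph{Many coordinates freeze.} Each index is blocked with probability at most $1/64$. So more than $m/8$ indices are blocked with probability at most $1/8$. Let $\mathcal E$ be the event that, at the end, at most $m/8$ indices are blocked and fewer than $m/4$ coordinates are frozen. On $\mathcal E$ we have $\dim V\ge m/8$ at every step. The steps are martingale differences, so
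\[
m\ge\E\|x\|_2^2=\gamma^2\sum_{\text{steps}}\E\dim V\ge8m\Pr[\mathcal E].
\]
Thus at least $m/4$ coordinates freeze with probability at least $3/4$. We run the walk $m$ times and return the first endpoint for which this happens. It remains to show that, with probability $1-O(1/m)$, the second conclusion holds for all $m$ endpoints.

\emph{Small tests.} For a listed vector $y=\pm\sqrt\kappa\,u$, the quantity $\langle y,\delta_s\rangle^2$ is at most $\gamma^2m\kappa$ and has conditional mean at most $\gamma^2\kappa$. By Azuma's inequality, $\sum_s\langle y,\delta_s\rangle^2\le65\kappa$ except with probability $\exp(-m^2/128)$. We may assume this for all listed vectors and all runs. Since $1+t\ge\ee^{t-t^2}$ for $|t|\le1/2$, at the end we have $\Theta_y\ge\ee^{\langle y,x\rangle-65\kappa}$. By \eqref{eq:exp}, $\hat H_a(x)\le2\Phi_a\le192$. By \eqref{eq:uniform}, $H^{\rm s}_a(x)\le195$.

\emph{Large tests.} For any fixed vector $y$, the conditional mean of $\ee^{\langle y,\delta_s\rangle}$ is at most $\ee^{\gamma^2\|y\|_2^2/2}$. So the endpoint of a run satisfies $\E\,\ee^{\langle y,x\rangle}\le\ee^{32\|y\|_2^2}$. By \eqref{eq:exp}, $\E H^{\rm l}_a(x)\le2m^{-33}$. Markov's inequality and a union bound give $H_a^{\rm l}(x)\le1$ for all $a$ and all runs, except with probability $2m^{-31}$.
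\end{proof}

\begin{remark}
We described the walk in exact arithmetic. In the bit model, round the listed vectors and the steps toward zero to multiples of $m^{-C}$, for a large constant $C$. All numbers then have polynomially many bits. The steps remain symmetric, so $x$ and $\Phi_a$ remain martingales. Over the $64m^4$ steps, rounding moves $x$ and each blocked $\Phi_a$ by $o(1)$ in total, and the slack in the bounds above absorbs this.
\end{remark}

\subsection{Final Algorithm}

\begin{algorithm}[H]
\caption{Sparsify$(w,n,\eps)$}\label{alg:final}
\While{$m=|\supp w|$ exceeds $C_2n/\eps^2$}{
Restrict the matroid to $\supp w$. Obtain $X$ and $(\calD_a)$ from Lemma~\ref{lem:weights}.\\
Obtain $x$ from Lemma~\ref{lem:walk}. Negate it if necessary, so that at least $m/8$ entries are at most $-1+1/m$. Set those entries to $-1$.\\
Replace $w_e$ by $w_e(1+x_e)$ for every $e\in\supp w$.}
\Return{$w$}
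\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
The trace of a quotient on $\supp w$ is a quotient of the restricted matroid. By Lemmas~\ref{lem:weights} and~\ref{lem:walk}, each iteration of Algorithm~\ref{alg:final} has $|\sum_{e\in A}w_ex_e|=O(\sqrt{n/m})\,w(A)$ for all quotients $A$. Setting entries to $-1$ adds at most $w(A)/m$ to this error. So Claim~\ref{clm:iterate} applies.

An iteration fails with probability $O(1/m)$. This remains true if we cut off the samplers after a large polynomial number of steps. The values of $m$ decrease geometrically, so the total failure probability is $O(\eps^2/(C_2n))\le1/(10n)$. There are $O(\log|E|)$ iterations, and each takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Write $\calC=\{Gz:z\in\F^n\}$. The rows of $G$ form a matroid of rank $n$, whose rank oracle is Gaussian elimination. The rows that annihilate a given $z$ form a flat, so the support of $Gz$ is a quotient. Now apply Theorem~\ref{thm:matroid}.
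\end{proof}

\section{Sparsifying Codes and Predicates over Abelian Groups}\label{sec:abelian}

We pass from matroids to groups through submodular functions, which is the setting of \cite{Qua24}. Let $\rho:2^E\to\Z_{\ge0}$ be monotone and submodular, with $\rho(\emptyset)=0$. A set $F$ is \emph{closed} if $\rho(F+e)>\rho(F)$ for all $e\notin F$.

\begin{lemma}\label{lem:poly}
Given an oracle for $\rho$ with $\rho(E)\le n$, the complements of the closed sets can be $(1\pm\eps)$-sparsified to size $O(n/\eps^2)$ in randomized polynomial time, with high probability.
\end{lemma}

\begin{proof}
By a theorem of Edmonds \cite{Edm70}, $\rk(S)=\min_{S'\subseteq S}(\rho(S')+|S\setminus S'|)$ is the rank function of a matroid. Its rank is at most $n$, and $\rk$ can be computed in polynomial time by submodular minimization \cite{GLS81}. Let $F$ be closed and let $e\notin F$. By submodularity, $\rho(S'+e)\ge\rho(S')+1$ for all $S'\subseteq F$. Hence $\rk(F+e)\ge\rk(F)+1$. So $F$ is a flat, and Theorem~\ref{thm:matroid} applies.
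\end{proof}

For a finite Abelian group $\Gamma$, let $\len(\Gamma)\le\log_2|\Gamma|$ be the number of prime factors of $|\Gamma|$, counted with multiplicity.

\begin{theorem}\label{thm:group}
Let $\Gamma$ be given as a product of cyclic groups of prime-power order, and let $\calC$ be a subgroup of $\Gamma^m$ given by generators. If $\len(\calC)\le n$, then a $(1\pm\eps)$-sparsifier of $\calC$ of size $O(n/\eps^2)$ can be computed in randomized polynomial time, with high probability.
\end{theorem}

\begin{proof}
Let $\calC_S$ be the subgroup of codewords that vanish on $S$, and let $\rho(S)=\len(\calC)-\len(\calC_S)$. This can be computed by linear algebra over $\Z$. The function $\rho$ is monotone. It is submodular because $\calC_{S\cup S'}=\calC_S\cap\calC_{S'}$ and $\calC_{S\cap S'}\supseteq\calC_S+\calC_{S'}$. If $F$ is the zero set of a codeword $c$ and $e\notin F$, then $c\in\calC_F\setminus\calC_{F+e}$. So $F$ is closed, and Lemma~\ref{lem:poly} applies.
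\end{proof}

The reductions in the next proof follow \cite{KPS25}, with a tighter bound on the group.

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Suppose first that $P$ is affine over a finite group $\Gamma$. Under any assignment, the values of the $m$ affine forms make up a word in a fixed subgroup $\calC\le\Gamma^m$ with $n+1$ generators: one for each variable and one for the constant terms. The support of this word is the set of satisfied constraints. Each generator has order dividing $|\Gamma|$, so $\len(\calC)\le(n+1)\len(\Gamma)$. Theorem~\ref{thm:group} gives size $O(n\len(\Gamma)/\eps^2)$.

For the first item, it remains to replace an arbitrary $\Gamma$ by a finite group of length $O(r\log r)$. Let $\Lambda\le\Z^{r+1}$ be generated by the vectors $(x,1)$ with $P(x)=0$. The affine form of $P$ defines a homomorphism $\Z^{r+1}\to\Gamma$ that vanishes on $\Lambda$. So for Boolean $x$, we have $(x,1)\in\Lambda$ if and only if $P(x)=0$. Thus $P$ is affine over $\Z^{r+1}/\Lambda\cong\Z^k\times\Gamma_0$, where $\Gamma_0$ is finite. By the Smith normal form, $|\Gamma_0|$ divides a nonzero minor of a $0/1$ matrix with $r+1$ rows, so $|\Gamma_0|\le(r+1)!$. For a large prime $q$, some homomorphism $\Z^k\to\Z_q$ sends each of the finitely many relevant nonzero vectors to a nonzero value. Hence $P$ is affine over $\Z_q\times\Gamma_0$, which has length $O(r\log r)$.

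For the second item, introduce a new variable for each of the $O(n^\ell)$ multilinear monomials of degree at most $\ell$. The constraints become affine, of arity at most $2^r$, and the first item applies.

For the third item, we may assume $|P^{-1}(1)|\ge2$. Cover $P^{-1}(1)$ by $s$ of its two-element subsets. The indicator of such a pair has degree at most $r-1$ over $\F_2$, since the two top monomials cancel. Together, these indicators show that $P$ has degree $r-1$ over $\F_2^s$.
\end{proof}

\section{Sparsifying Arbitrary CSPs}\label{sec:chain}

We now prove Theorem~\ref{thm:chain}. Let $|E|=m$ and $\CL(\calF)\le n$. We use two standard results, in which $s$ is uniform in $\{\pm1\}^E$.

\begin{fact}[Dudley; see {\cite[Section 8.3]{Ver18}}]\label{fact:vc}
If $\calG\subseteq2^E$ has VC dimension at most $n$, then $\E\max_{G\in\calG}\sum_{e\in G}s_e=O(\sqrt{mn})$.
\end{fact}

\begin{fact}[Contraction principle {\cite[Chapter 4]{LT91}}]\label{fact:contract}
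If $I$ is a bounded interval, $\mathcal T\subseteq I^E$, and $\varphi:I\to\R$ is $L$-Lipschitz, then $\E\sup_{t\in\mathcal T}\sum_es_e\varphi(t_e)\le L\,\E\sup_{t\in\mathcal T}\sum_es_et_e$.
\end{fact}

\begin{lemma}\label{lem:dual}
Let $b\in\R_{>0}^E$, and let $\xi$ be uniform in $[-1,1]^E$. With probability at least $1/2$, there is $z\in\R^E_{\ge0}$ with $\sum_ez_e\le C\sqrt{mn}$ such that $|\sum_{e\in A}\xi_eb_e|\le\sum_{e\in A}z_eb_e$ for all $A\in\calF$.
\end{lemma}

\begin{proof}
Let $\calG$ consist of all unions of sets of the form $\{e\in A:b_e\ge t\}$, with $A\in\calF$ and $t\ge0$. Suppose that $\calG$ shatters $\{e_1,\dots,e_k\}$, where $b_{e_1}\ge\dots\ge b_{e_k}$. For each $i$, some set $\{e\in A_i:b_e\ge t_i\}$ contains $e_i$ and no other $e_j$. For $j<i$ we have $b_{e_j}\ge t_i$, so $e_j\notin A_i$. Hence $k\le n$, and $\calG$ has VC dimension at most $n$.

Let $\mathcal U$ be the set of $u\in[0,1]^E$ of the form $u_e=b_e\sum_{A\ni e}\lambda_A$ with $\lambda\in\R_{\ge0}^{\calF}$. Given such a $u$, draw independent exponential variables $t_A$ of rates $\lambda_A$. The set $\bigcup_A\{e\in A:b_e\ge t_A\}$ belongs to $\calG$, and it contains $e$ with probability $1-\ee^{-u_e}$. So $(1-\ee^{-u_e})_e$ lies in the convex hull of the indicator vectors of $\calG$. The function $-\ln(1-t)$ is $\ee$-Lipschitz on $[0,1-1/\ee]$. By Jensen's inequality and Facts~\ref{fact:vc} and~\ref{fact:contract},
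\[
\E\max_{u\in\mathcal U}\langle\xi,u\rangle\le\E\max_{u\in\mathcal U}\langle s,u\rangle=O(\sqrt{mn}).
\]
By linear programming duality, $\max_{u\in\mathcal U}\langle\xi,u\rangle$ is the minimum of $\sum_ez_e$ over all $z\ge0$ that satisfy $\sum_{e\in A}z_eb_e\ge\sum_{e\in A}\xi_eb_e$ for every $A\in\calF$. Add the optimal vectors for $\xi$ and $-\xi$, and apply Markov's inequality.
\end{proof}

Let $\eta=1000\,C\sqrt{n/m}$, with $C$ as in Lemma~\ref{lem:dual}. For $w\in\R_{>0}^E$, define $\GM(w)=(\prod_ew_e)^{1/m}$ and
\[
\calK(w)=\{y\in\R^E:\ |y_e|\le w_e\ \ \forall e,\quad|y(A)|\le\eta\,w(A)\ \ \forall A\in\calF\},\qquad\psi(w)=\vol(\calK(w))^{1/m}.
\]

\begin{lemma}\label{lem:volume}
If $m\ge100$, then $\psi(w)\ge1.9\,\GM(w)$ for every $w\in\R_{>0}^E$.
\end{lemma}

\begin{proof}
Products of vectors in this proof are coordinatewise. Fix $b\in\R_{>0}^E$. For $\xi$ and $z$ as in Lemma~\ref{lem:dual}, put $k_e=\lfloor z_e/\eta\rfloor$. Then $\sum_ek_e\le m/1000$ and $\xi b\in\calK((\one+k)b)$. The number of such nonnegative integer vectors $k$ is at most $(1001\,\ee)^{m/1000}\le1.008^m$. So one of them satisfies
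\begin{equation}\label{eq:somek}
\psi((\one+k)b)\ge2^{-1/m}\cdot\frac2{1.008}\,\GM(b)\ge1.97\,\GM(b).
\end{equation}

We have $\calK(v)+\calK(v')\subseteq\calK(v+v')$, and $\psi$ is homogeneous of degree one. By the Brunn--Minkowski inequality, $\psi$ is concave. A supergradient $g$ at $w$ therefore satisfies $\psi(v)\le\langle g,v\rangle$ for all $v>0$, with equality at $v=w$. Since $\psi(v)\ge\min(1,\eta)\GM(v)$, letting $v_e\to\infty$ shows that every $g_e$ is positive. Take $b_e=1/g_e$ in \eqref{eq:somek}. This gives
\[
1.97/\GM(g)\le\langle g,(\one+k)b\rangle\le1.001\,m .
\]
By the AM--GM inequality, $\psi(w)=\langle g,w\rangle\ge m\,\GM(g)\GM(w)\ge1.9\,\GM(w)$.
\end{proof}

The last step is the classical pigeonhole argument for partial colorings (see \cite{Gia97}).

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
We may assume $n=\CL(\calF)\ge1$. Restricting to $\supp w$ does not increase the chain length, so it suffices to verify the hypothesis of Claim~\ref{clm:iterate} when $w>0$ and $m\ge100$.

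By Lemma~\ref{lem:volume}, the set of $x\in[-1,1]^E$ with $(w_ex_e)_e\in\calK(w)$ has volume at least $1.9^m$. Averaging over $t\in[-1,0]^E$, we find a translate $t+\{0,1\}^E$ with at least $1.9^m$ points in this set. A Hamming ball of radius $m/4$ has at most $1.76^m$ points, so two of these points differ in more than $m/4$ coordinates. Their difference $x\in\{0,\pm1\}^E$ satisfies $|\sum_{e\in A}w_ex_e|\le2\eta\,w(A)$ for all $A\in\calF$. One of $x$ and $-x$ has at least $m/8$ entries equal to $-1$.
\end{proof}

\section{Applications Beyond CSPs}\label{sec:apps}

We finish by proving the two items of Corollary~\ref{cor:apps}.

\subsection{Linear-Size Hypergraph and Hedge-graph Sparsifiers}

A \emph{hedge} is a set of edges, and it is cut if any of its edges is cut \cite{GKP17}. A hyperedge is the special case of a clique. For a set $S$ of hedges, let $\rho(S)$ be the rank of their union in the graphic matroid on the $n$ vertices. This function is monotone, submodular and less than $n$.

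Fix a partition of the vertices, and let $F$ be the set of hedges that have no edge between different parts. Any other hedge joins two components of the union of $F$, so $F$ is closed. Lemma~\ref{lem:poly} now proves the first item. The sparsifier in fact preserves all multiway cuts as well. \qed

\subsection{Optimal Cayley-graph Sparsification over $\F_2^n$}

We use the correspondence of \cite{KPS24}. Consider a Cayley graph over $\F_2^n$ whose generators $s$ have weights $w_s$. Whatever the weights, its Laplacian is diagonal in the basis of characters. The character indexed by $z\in\F_2^n$ has eigenvalue $2\sum_{s:\langle s,z\rangle=1}w_s$, which is twice the weight of the codeword $(\langle s,z\rangle)_s$. A sparsifier of this code is therefore a spectral sparsifier of the graph, and Theorem~\ref{thm:code} proves the second item. \qed

\end{document}
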